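\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,tikz-cd}
\usepackage[hidelinks]{hyperref}

\makeatletter
\let\c@equation\c@subsubsection
\makeatother
\renewcommand{\theequation}{\thesubsubsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\A}{\mathbf A}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\renewcommand{\P}{\mathbf P}
\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}
\newcommand{\sN}{\mathcal N}
\newcommand{\CM}{\mathrm{CM}}
\newcommand{\Cor}{\mathrm{Corr}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\FFlat}{\mathrm{FFlat}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\dec}{\mathrm{dec}}
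\newcommand{\Lhtp}{L_{\A^1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\title{Cohen--Macaulay schemes and algebraic K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $d\geq 1$, the moduli of projective Cohen--Macaulay schemes of pure dimension $d$ has the $\A^1$-homotopy type of algebraic K-theory. The equivalence is given by the cohomology of the structure sheaf. It holds over every commutative ring, with no sheafification, stabilization, or group completion. In particular, the moduli of Cohen--Macaulay curves of any fixed arithmetic genus is motivically equivalent to $\mathrm{BGL}_\infty$.

We first prove that disjoint union is a group law on this moduli space up to $\A^1$-homotopy, by means of a degeneration that creates new connected components. We then identify the resulting infinite loop space using a moving lemma for finite flat correspondences.
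\end{abstract}

\maketitle
\tableofcontents
\parskip 0.2cm

\section{Introduction}

The theory of framed correspondences \cite{GP,EHKSY1} gives geometric descriptions of the infinite loop spaces of motivic spectra. Over a field, the spaces underlying the sphere spectrum, algebraic cobordism, and algebraic K-theory are obtained by group completion from the moduli of finite framed, finite syntomic, and finite flat schemes, respectively \cite{EHKSY1,EHKSY3,HJNTY}. All of these are moduli of $0$-dimensional schemes. By the comparison theorem of Elmanto, Hoyois, Khan, Sosnilo, and Yakerson \cite{EHKSY2}, the transfers behind this theory are the Gysin maps defined by motivic fundamental classes \cite{DJK}. Gysin maps exist in every relative dimension, so one is led to ask whether the moduli of projective schemes of \emph{positive} dimension are also motivic infinite loop spaces. In topology, the corresponding phenomenon for surfaces is the theorem of Madsen and Weiss \cite{MW}.

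This paper answers the question for algebraic K-theory, in all dimensions and over an arbitrary base. The answer is simpler than in dimension $0$, as no group completion is required.

\subsection{The moduli of Cohen--Macaulay schemes}
For a scheme $S$ and $d\geq 0$, let $\CM_d(S)$ be the groupoid of flat, proper, finitely presented morphisms $f\colon X\to S$ that admit a relatively ample invertible sheaf and whose fibers are nonempty, Cohen--Macaulay, and of pure dimension $d$. The fibers need not be reduced or connected, and no polarization is chosen. For $d=0$, these are the finite locally free $S$-schemes of positive degree. Pushing forward the structure sheaf defines a map of presheaves
\[
\chi\colon \CM_d\to K,\qquad (f\colon X\to S)\mapsto Rf_*\sO_X,
\]
where $K(S)$ is the K-theory space of perfect complexes.

\begin{thm}\label{thm:main}
Let $d\geq 1$. For every commutative ring $A$, the map
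\[
\chi\colon \lvert\CM_d(\Delta^\bullet_A)\rvert\longrightarrow \lvert K(\Delta^\bullet_A)\rvert
\]
is an equivalence of spaces. In particular, if $A$ is regular Noetherian, then $\lvert\CM_d(\Delta^\bullet_A)\rvert\simeq K(A)$.
\end{thm}

Let $\CM_{d,n}\subset\CM_d$ consist of the families whose fibers satisfy $\chi(\sO)=n$. For example, $\CM_{1,1-g}$ parametrizes Cohen--Macaulay curves of arithmetic genus $g$.

\begin{cor}\label{cor:main}
Let $S$ be a regular Noetherian scheme of finite dimension, let $d\geq 1$, and let $n\in\Z$. Regard $\CM_d$ as a presheaf on smooth $S$-schemes.
\begin{enumerate}
\item There is an equivalence $L_{\mathrm{zar}}\Lhtp\CM_d\simeq\Omega^\infty_{\mathbf T}\mathrm{KGL}$, and $\CM_{d,n}$ is motivically equivalent to $\mathrm{BGL}_\infty$.
\item For every oriented motivic ring spectrum $E$ over $S$,
\[
E^{*,*}(\CM_{d,n})\simeq E^{*,*}(S)[[\lambda_1,\lambda_2,\dotsc]],\qquad \lambda_i=c_i(Rf_*\sO_X).
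\]
\end{enumerate}
\end{cor}

Thus the $\lambda_i$ are the only characteristic classes of Cohen--Macaulay families, and they satisfy no relations. This is an analogue of the Mumford conjecture that holds integrally and in each fixed genus. By contrast, the local geometry of these moduli is arbitrarily bad, already along the locus of smooth surfaces \cite{Vakil}.

The closest earlier result is due to Hoyois, Jelisiejew, Nardin, Totaro, and Yakerson \cite{HJNTY}. They show that $\CM_{0,n}$ is $\A^1$-equivalent to $\mathrm{BGL}_{n-1}$ for $n\geq 1$, so that K-theory appears after group completion. We use both their theorem and their degeneration of an algebra to a square-zero extension. Two limitations should be stated. Our homotopies leave the class of local complete intersections, so we do not obtain the analogous statement for algebraic cobordism or for the sphere spectrum. They also change the polarization, so Theorem~\ref{thm:main} does not bear on Hartshorne's connectedness question for Cohen--Macaulay curves in $\P^3$ \cite{Hartshorne}.

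\subsection{Outline of the proof}
Disjoint union makes $M=\lvert\CM_d(\Delta^\bullet_A)\rvert$ a nonunital $\sE_\infty$-space. In Section~\ref{sec:grouplike} we show that it is already an infinite loop space. The geometric input is that every Cohen--Macaulay family of positive dimension over an affine base can be deformed so as to split off a disjoint component. It follows that $\pi_0M$ is a group and that the disconnected schemes account for the whole homotopy type of $M$. We conclude by an induction in the spirit of the contractibility of the Ran space \cite[\S3.4.1]{BD}.

In Section~\ref{sec:K} we compare $M$ with K-theory. A projective family need not admit a finite map to $T=(\P^1)^d$. However, a moving lemma in the style of Friedlander and Lawson \cite{FL} shows that it admits a canonical \emph{virtual} finite flat cover that does. This reduces the problem to finite flat $T$-schemes, and then to vector bundles on $T$.

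\subsection{Conventions and notation}
\begin{itemize}
\item $\Delta^\bullet_V$ is the standard cosimplicial scheme over $V$, and $\Lhtp F(V)=\lvert F(\Delta^\bullet_V)\rvert$.
\item A \emph{homotopy} in $F(S)$ is an object of $F(S\times\A^1)$, with endpoints at $0$ and $1$. We write $x\sim y$ if $x$ and $y$ are joined by a finite chain of homotopies and isomorphisms.
\item $\FFlat(S)$ and $\Vect(S)$ are the groupoids of finite locally free $S$-schemes and $\sO_S$-modules. They are commutative monoids under $\sqcup$ and $\oplus$.
\item $(-)^\gp$ is group completion, which commutes with $\Lhtp$.
\item $kX$ is the disjoint union of $k$ copies of $X$, and $Z(s)$ is the zero scheme of a section $s$. Direct images along finite morphisms are often suppressed.
\item Except in \S\ref{ssec:conclusion}, all schemes are quasi-projective over $\Z$, apart from fibers and spectra of fields.
\end{itemize}

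\section{Preliminaries}

In \S\ref{ssec:homotopies} we collect some elementary homotopies. In \S\ref{ssec:test} we explain how to represent homotopy classes by single families, and in \S\ref{ssec:general} we prove a general position lemma over $\Z$.

\subsection{Square-zero extensions}\label{ssec:homotopies}

\subsubsection{}\label{sssec:exact}
Let $Y\in\CM_d(S)$ with $d\geq 0$. A coherent sheaf on $Y$ is \emph{admissible} if it is flat over $S$ and maximal Cohen--Macaulay on each fiber, zero stalks being allowed. Admissible sheaves are closed under extensions. They include the vector bundles on any $Z\in\CM_d(S)$ that is finite over $Y$.

Given an exact sequence $0\to\sM'\to\sM\to\sM''\to 0$ of admissible sheaves, pull it back to $Y\times\A^1$ and then along multiplication by the coordinate $t$ on $\sM''$. This gives a homotopy $\sM'\oplus\sM''\sim\sM$, which is natural and additive in the sequence. The same construction applies to vector bundles. In particular, in a bounded exact complex of vector bundles, the sum of the odd terms is homotopic to the sum of the even terms.

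\subsubsection{}
For $\sM$ admissible, let $Y[\sM]=\Spec_Y(\sO_Y\oplus\sM)$ with $\sM^2=0$. This is an object of $\CM_d(S)$, and homotopies of $\sM$ induce homotopies of $Y[\sM]$.

Let $C\in\CM_d(S)$ be finite over $Y$, and suppose that $\sO_Y\to\sO_C$ is injective with admissible cokernel. Following \cite[\S2]{HJNTY}, consider the Rees algebra $\sO_Y+t\sO_C[t]\subset\sO_C[t]$. As a module it is an extension of $(\sO_C/\sO_Y)[t]$ by $\sO_Y[t]$, so its spectrum lies in $\CM_d(S\times\A^1)$. It gives a homotopy
\begin{equation}\label{eq:rees}
C\sim Y[\sO_C/\sO_Y],
\end{equation}
natural in the $Y$-scheme $C$. If $Z\in\CM_d(S)$ is finite over $Y$, we may take $C=Y[\sM]\sqcup Z$ and get
\begin{equation}\label{eq:peel}
Y[\sM]\sqcup Z\sim Y[\sM\oplus\sO_Z].
\end{equation}
The total spaces of all these homotopies are finite and surjective over $Y\times\A^1$.

\subsection{Test families}\label{ssec:test}

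\subsubsection{}\label{sssec:gluing}
A presheaf satisfies \emph{closed gluing} if it sends $\varnothing$ to a point and pushouts of closed immersions to pullbacks \cite[\S A.2]{EHKSY1}. Flat modules and finite locally free modules satisfy closed gluing by Milnor patching \cite[Th\'eor\`eme 2.2]{Ferrand}. Hence so do flat schemes of finite type together with invertible sheaves on them, and finite locally free schemes together with a map to a fixed scheme. Properness, ampleness, and conditions on the fibers can be checked on the two closed pieces.

\subsubsection{}
Let $V$ be affine, let $F$ be a presheaf of groupoids on affine $V$-schemes satisfying closed gluing, and let $F'\subset F$ be a full subpresheaf closed under isomorphisms. For a simplicial complex $\Sigma$ on the vertices $0,\dotsc,n$, let $V_\Sigma\subset\Delta^n_V$ be the union of the corresponding faces. It is an affine scheme.

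A \emph{test family} consists of such a complex $\Sigma$, a subcomplex $\Sigma_0$, and an object $x\in F(V_\Sigma)$ that lies in $F'$ over each simplex of $\Sigma_0$. It defines a map of pairs
\[
(\lvert\Sigma\rvert,\lvert\Sigma_0\rvert)\to(\Lhtp F(V),\Lhtp F'(V)).
\]
A homotopy of $x$ is \emph{allowed} if it lies in $F'$ over each simplex of $\Sigma_0$. It then induces a homotopy of maps of pairs.

\begin{lem}\label{lem:test}
Up to homotopy, every map from a finite polyhedral pair to $(\Lhtp F(V),\Lhtp F'(V))$ is defined by a test family.
\end{lem}

\begin{proof}
By attaching cells, choose a simplicial set $Y$ and a trivial Kan fibration of simplicial spaces $Y\to F(\Delta^\bullet_V)$. Let $Y'$ be the preimage of $F'(\Delta^\bullet_V)$. Then $Y'\to F'(\Delta^\bullet_V)$ is also a trivial Kan fibration, and both maps induce equivalences on geometric realizations \cite[\S A.5.3]{SAG}. By simplicial approximation, the given map is homotopic to a simplicial map $(\Sigma,\Sigma_0)\to(Y,Y')$ from an iterated barycentric subdivision. By closed gluing, a map $\Sigma\to F(\Delta^\bullet_V)$ is an object of $F(V_\Sigma)$.
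\end{proof}

\subsection{General position}\label{ssec:general}

The following is a standard argument from strong approximation.

\begin{lem}\label{lem:points}
Let $B\subset\A^N_\Z$ be a constructible subset whose fibers over $\Spec\Z$ have codimension at least $2$. For every large enough $\nu$, there is a ring $R$, free of rank $\nu$ over $\Z$, and a morphism $\Spec R\to\A^N_\Z$ that misses $B$.
\end{lem}

\begin{proof}
The closure of $B$ satisfies the same hypothesis. We may therefore assume that $B$ is cut out by polynomials of degree less than some $q\geq 3$. Then $B(\kappa)\neq\kappa^N$ for every field $\kappa$ with at least $q$ elements. Suppose $2^\nu\geq q$, and let $R$ be the ring of integers in a number field $F$ of degree $\nu$ in which all primes less than $q$ are inert. All residue fields of $R$ have at least $q$ elements.

Choose $a\in R^N$ outside $B(F)$. It reduces into $B$ only at a finite set $P_0$ of maximal ideals. Choose $b\in R^N$ that reduces outside $B$ at $P_0$ and does not lie on the cone over $B_F$ with vertex $a$. This is possible because the cone is not dense, while every congruence class in $R^N$ is. The line $u\mapsto a+u(b-a)$ meets $B$ only over a finite set $P$ of maximal ideals. Now take $u\in R$ congruent to $1$ at $P_0$ and to $0$ at $P-P_0$.
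\end{proof}

\subsubsection{}
Let $e\geq 1$ and let $C\to S$ be a proper morphism with fibers of dimension at most $e$. A section $g$ of an invertible sheaf on $C\times\P^1$ is \emph{good} if $Z(g)$ is finite over $C$ and the fibers of $Z(g)\to S\times\P^1$ have dimension less than $e$. In this case $Z(g)$ is a relative effective Cartier divisor over $C$, hence finite locally free over $C$. It surjects onto $C$ if the invertible sheaf is ample.

\begin{lem}\label{lem:good}
Let $f$ be a section of a globally generated invertible sheaf $\sH$ on $C\times\P^1$. There is an ample invertible sheaf $\sL$ on $C\times\P^1$ with the following property. For every large enough $\nu$, there exist a ring $R$, free of rank $\nu$ over $\Z$, and sections $g$ of $\sL_R$ and $h$ of $(\sL\otimes\sH)_R$, such that $g$ is good over $R$ and $(1-t)fg+th$ is good over $R[t^{\pm1}]$.
\end{lem}

\begin{proof}
Embed $C$ in a projective space over $\Z$ and let $\sL=\sO(n,n)$. We take for $g$ a linear combination of the monomials of bidegree $(n,n)$, and for $h$ a linear combination of their products with finitely many generators of $\sH$. The pairs $(g,h)$ form an affine space $\A^N_\Z$.

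Over an algebraically closed field, a section fails to be good exactly when it vanishes identically on $\{c\}\times\P^1$ for some point $c\in C$, or on $\Gamma\times\{z\}$ for some $(s,z)\in S\times\P^1$ and some $e$-dimensional component $\Gamma$ of $C_s$. These are irreducible varieties of positive dimension. On each of them the monomials span a space of dimension at least $n+1$, and so do their products with a suitable generator of $\sH$. Hence, for fixed $t\neq 0$ and fixed $c$ or $(s,z)$, the pairs for which $g$ or $(1-t)fg+th$ fails have codimension at least $n+1$.

The parameters $t$, $c$, and $(s,z)$ range over schemes of finite type that do not depend on $n$. For large $n$, the bad pairs thus form a constructible subset of $\A^N_\Z$ of fiberwise codimension at least $2$. We conclude by Lemma~\ref{lem:points}.
\end{proof}

\section{The group law}\label{sec:grouplike}

In this section we show that $\Lhtp\CM_d$ is its own group completion. In \S\ref{ssec:split} we construct the degeneration on which the proof rests. In \S\ref{ssec:pi0} we deduce that $\pi_0$ is a group, and in \S\ref{ssec:gp} we treat the higher homotopy groups.

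Throughout this section, $d\geq 1$, $V$ is a connected affine scheme, and $M=\Lhtp\CM_d(V)$.

\subsection{Splitting off components}\label{ssec:split}

\subsubsection{}\label{sssec:divisor}
Let $W$ be affine and let $X\in\CM_d(W)$. By a theorem of Gabber, Liu, and Lorenzini \cite[Theorem 5.1]{GLL}, there is a relatively very ample invertible sheaf $\sL$ on $X$ with a section $s$ whose zero locus contains no positive-dimensional irreducible component of any fiber. Since the fibers have no embedded points, $D=Z(s)$ is a relative effective Cartier divisor, and $D\in\CM_{d-1}(W)$. Fix sections $\sigma_0,\dotsc,\sigma_r$ generating $\sL$. For $m\geq 1$, put
\[
P_m=\Proj_X\Sym(\sO\oplus\sL^{-m}),\qquad B_m=P_m\times_XD.
\]
Let $x_m\in\Gamma(P_m,\sO(1))$ and $y_m\in\Gamma(P_m,\sL^m(1))$ be the homogeneous coordinates.

\begin{prop}\label{prop:split}
For every $n\geq 1$, there exist $m\geq 1$, an object $X'\in\CM_d(W)$, and a chain of homotopies
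\[
X\sim X'\sqcup nB_m
\]
in $\CM_d(W)$. Each homotopy in the chain comes with a proper surjective morphism to $X\times\A^1$ and an invertible sheaf that is ample relative to it. These data agree at the common endpoints, and at the start they are $\mathrm{id}_X$ and $\sO_X$.
\end{prop}

\begin{proof}
Let $m=2^{n(r+1)+1}$. We first deform to the normal cone of $D$, using the divisor
\[
Z(sx_1-(1-t)y_1)\subset P_1\times\A^1.
\]
Its equation vanishes identically on no component of a fiber over $W\times\A^1$, so it lies in $\CM_d(W\times\A^1)$. At $t=0$ it is $X$, and $x_1$ trivializes $\sO(1)$ there. At $t=1$ it is $X_1=Z(sx_1)$.

Let $Y=Z(sx_m)\subset P_m$, which also lies in $\CM_d(W)$. Since $(s,x_1)$ and $(s,x_m)$ are regular sequences, we have
\[
\sO_{X_1}=\sO_X\times_{\sO_D}\sO_{B_1}\quad\text{and}\quad\sO_Y=\sO_X\times_{\sO_D}\sO_{B_m}.
\]
The map $P_1\to P_m$ given by $(x_m,y_m)=(x_1^m,y_1^m)$ restricts to a finite map $X_1\to Y$ that is the identity on $X$ and on $D$. Hence $\sO_Y\to\sO_{X_1}$ is injective, with cokernel
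\[
\sM=\sO_{B_1}/\sO_{B_m}=\bigoplus_{j=1}^{m-1}\sL^{-j}\otimes\sO_{B_m}(-1),
\]
where the $j$th summand is generated by $x_1^{m-j}y_1^j$. By~\eqref{eq:rees}, $X_1\sim Y[\sM]$.

We now deform $\sM$ so that it acquires trivial summands. For $0\leq k<n$ and $I\subset\{0,\dotsc,r\}$, let $a_k(I)=\sum_{i\in I}2^{k(r+1)+i}$. For fixed $k$, the sections $\sigma_i^{a_k(\{i\})}$ have no common zero, so their Koszul complex is exact. By \ref{sssec:exact},
\[
\bigoplus_{\lvert I\rvert\text{ odd}}\sL^{-a_k(I)}\sim\bigoplus_{\lvert I\rvert\text{ even}}\sL^{-a_k(I)}.
\]
Dualizing and tensoring with $\sL^{-m}$ gives
\[
\bigoplus_{\lvert I\rvert\text{ odd}}\sL^{-m+a_k(I)}\sim\bigoplus_{\lvert I\rvert\text{ even}}\sL^{-m+a_k(I)}.
\]
The right-hand sides contain $\sO$ and $\sL^{-m}$, as the terms with $I=\varnothing$. On the other hand, the integers $a_k(I)$ with $\lvert I\rvert$ odd are pairwise distinct and lie strictly between $0$ and $m/2$. The $2n$ left-hand sides are therefore disjoint summands of $\bigoplus_{j=1}^{m-1}\sL^{-j}$. It follows that $\sM$ is homotopic to a vector bundle on $B_m$ having $n$ copies of $(\sO\oplus\sL^{-m})(-1)$ as a summand. Each copy surjects onto $\sO_{B_m}$, so $\sM\sim\sM'\oplus\sO_{B_m}^{\oplus n}$ for some vector bundle $\sM'$ on $B_m$. By~\eqref{eq:peel},
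\[
X\sim X_1\sim Y[\sM]\sim Y[\sM'\oplus\sO_{B_m}^{\oplus n}]\sim Y[\sM']\sqcup nB_m.
\]

Every homotopy after the first is finite and surjective over $Y\times\A^1$, and we equip it with the pullback of $\sO_Y(1)$. We equip the first with $\sO(m)$. This proves the remaining assertions.
\end{proof}

\subsubsection{}
Let $\CM^\dec_d(W)\subset\CM_d(W)$ be the full subgroupoid of \emph{decomposable} objects, that is, disjoint unions of two objects of $\CM_d(W)$.

\begin{prop}\label{prop:dec}
The map $\Lhtp\CM_d^\dec(V)\to\Lhtp\CM_d(V)$ is an equivalence.
\end{prop}

\begin{proof}
We cannot apply Lemma~\ref{lem:test} to $\CM_d$ itself, since gluing may destroy projectivity. Let $\Pol_n$ be the presheaf of tuples $(X,\sL_0,\dotsc,\sL_n)$ with $X\in\CM_d$ and each $\sL_i$ ample. It satisfies closed gluing by \ref{sssec:gluing}. Let $\Pol_n^\Q$ be the colimit of the sequence of self-maps of $\Pol_n$ that raise all the $\sL_i$ to the powers $2,3,4,\dotsc$. Then $\Pol^\Q_\bullet$ is the \v Cech nerve of the objectwise surjective map $\Pol_0^\Q\to\CM_d$. Its colimit is thus $\CM_d$, and the same holds for the decomposable parts. It suffices to prove the statement for each $\Pol_n^\Q$.

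By compactness and Lemma~\ref{lem:test}, a relative homotopy class is represented by a test family $(X,\sL_0,\dotsc,\sL_n)$ at some finite stage. Apply Proposition~\ref{prop:split} over $W=V_\Sigma$, and write $\sO(1)$ for the relatively ample sheaves that it provides. For $k\gg0$, the sheaves $\sL_i^k\otimes\sO(1)$ are ample on every homotopy in the chain. They lift the chain to $\Pol_n$, starting at $(X,\sL_0^k,\dotsc,\sL_n^k)$, and we can choose $k$ so that this is the image of our family at a later stage.

These homotopies are allowed, because a decomposition of $X$ over a simplex pulls back along a surjection to $X\times\A^1$. The chain ends at a decomposable family, so the relative homotopy class is trivial.
\end{proof}

\subsection{Connected components}\label{ssec:pi0}

\subsubsection{}
For $Y,Y'\in\CM_e(S)$, write $Y\succeq Y'$ if $Y\sim Y'\sqcup Y''$ for some $Y''\in\CM_e(S)$. This relation is transitive. It is compatible with disjoint unions, with base change, and with composition with a morphism $S\to S'$ in $\CM_{e'}(S')$.

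\begin{lem}\label{lem:archimedean}
For all $Y,Y'\in\CM_e(S)$, there is an integer $k$ such that $kY\succeq Y'$.
\end{lem}

\begin{proof}
Consider first a finite locally free surjection $C\to Y$, and let $\sE=\sO_C/\sO_Y$. By \S\ref{ssec:homotopies},
\[
2C\sim Y[\sE^{\oplus2}\oplus\sO_Y]\sim Y[\sE^{\oplus 2}]\sqcup Y,
\]
so $2C\succeq Y$. Conversely, $\sO_C$ is a quotient of a sum of copies of $\sN^{-1}$ for some globally generated invertible sheaf $\sN$ on $Y$, and $\sN^{-1}$ is a subbundle of a trivial bundle. Hence $\sO_Y^{\oplus k-1}\sim\sE'\oplus\sO_C$ for some $k$ and some vector bundle $\sE'$. Then $kY\sim Y[\sO_Y^{\oplus k-1}]\sim Y[\sE']\sqcup C$, so $kY\succeq C$.

It now suffices to show that $Y$ and $(\P^1)^e_S$ have a common finite locally free cover. Start with $C_0=Y$. Given $C_i\to(\P^1)^i_S$ with fibers of dimension at most $e-i$, where $i<e$, let $C_{i+1}=Z(g)\subset (C_i)_R\times\P^1$ for a good section $g$ as in Lemma~\ref{lem:good}. Then $C_e$ is finite locally free and surjective over $Y$, and finite over $(\P^1)^e_S$. Its fibers over $S$ are Cohen--Macaulay of pure dimension $e$, so they are flat and surjective over those of $(\P^1)^e_S$. We conclude by the fiberwise criterion for flatness.
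\end{proof}

\begin{prop}\label{prop:pi0}
The commutative semigroup $\pi_0M$ is a group.
\end{prop}

\begin{proof}
A nonempty commutative semigroup is a group if every equation $a=b+x$ has a solution. So we must show that $X\succeq X'$ for all $X,X'\in\CM_d(V)$.

Choose $\sL$, $D$, and $\sigma_0,\dotsc,\sigma_r$ on $X$ as in \ref{sssec:divisor}. Let $Q\to\P^r_\Z$ be the $\P^1$-bundle $\Proj\Sym(\sO\oplus\sO(-1))$. By Lemma~\ref{lem:archimedean}, there is an $n$ such that $nQ\succeq\P^1\times\P^r$ in $\CM_1(\P^r)$. The pullback of $Q$ along $(\sigma_0^m:\dotsb:\sigma_r^m)\colon D\to\P^r$ is $B_m$. Hence $nB_m\succeq\P^1\times D$ for \emph{every} $m$, and Proposition~\ref{prop:split} gives $X\succeq\P^1\times D$.

Next, apply~\eqref{eq:rees} to the fifth power map of $\P^1$. Using the Euler sequence and~\eqref{eq:peel}, we find
\[
\P^1\sim\P^1[\sO(-1)^{\oplus4}]\sim\P^1[\sO(-2)^{\oplus2}\oplus\sO^{\oplus2}]\sim\P^1[\sO(-2)^{\oplus2}]\sqcup2\P^1.
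\]
By iteration, $\P^1\times D\succeq k(\P^1\times D)$ for all $k$. Finally, $k(\P^1\times D)\succeq X'$ for some $k$, by Lemma~\ref{lem:archimedean}.
\end{proof}

\subsection{Group completion}\label{ssec:gp}

Let $G$ be the group completion of the $\sE_\infty$-monoid $M_+$ obtained by adding a disjoint unit to $M$.

\begin{thm}\label{thm:grouplike}
The canonical map $M\to G$ is an equivalence.
\end{thm}

\begin{proof}
Let $e\in\CM_d(V)$ represent the neutral element of $\pi_0M$, and let $\epsilon\colon M\to M$ be the map $e\sqcup(-)$. Then $\epsilon^2\simeq\epsilon$ and $G=M_+[e^{-1}]$, and $M\to G$ is bijective on $\pi_0$.

\emph{Step 1: $G$ is the telescope of $\epsilon$.} By \cite[Proposition 5.1]{BEHKSY}, this holds provided that the cyclic permutation of $3e$ is trivial in $\pi_1M$. We argue as in \cite[\S3]{HJNTY}. The homotopy~\eqref{eq:rees} from $3e$ to $e[\sO^{\oplus2}]$ is equivariant, and it carries the cyclic permutation to the action of an element of $\mathrm{SL}_2(\Z)$. This element is a product of elementary matrices, hence is $\A^1$-homotopic to the identity.

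\emph{Step 2: the fibers.} Since $\epsilon^2\simeq\epsilon$, the inclusions of the various copies of $M$ in the telescope are all homotopic. As the components of $G$ are simple, it follows that $\pi_j(M,x)\to\pi_j(G,x)$ is surjective for all $x$ and all $j\geq1$. Its kernel is the kernel of $\epsilon_*$. This kernel is killed by $y\sqcup(-)$ for every $y\in M$, because $y\sim y\sqcup e$.

Let $F_g$ be the fiber of $M\to G$ over $g$. We have shown that $F_g$ is connected and that its homotopy groups are these kernels. Consequently, for $\lvert I\rvert\geq 2$, the addition map
\begin{equation}\label{eq:addition}
\prod_{i\in I}F_{g_i}\to F_{\sum g_i}
\end{equation}
is trivial on all homotopy groups.

\emph{Step 3: a colimit formula.} Let $J$ be the category of finite sets with at least two elements and surjections. For $W$ connected, disjoint union defines a map
\[
\colim_{I\in J}\CM_d(W)^I\to\CM_d(W).
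\]
Every connected component of an object $X\in\CM_d(W)$ lies in $\CM_d(W)$. The fiber over $X$ is therefore the nerve of the poset of partitions of $\pi_0(X)$ into at least two blocks. This poset is empty if $X$ is connected, and it has a finest element otherwise. So the colimit is $\CM_d^\dec(W)$. Taking $W=\Delta^\bullet_V$ and using Proposition~\ref{prop:dec}, we get $M\simeq\colim_{I\in J}M^I$. Passing to fibers over $g\in G$,
\begin{equation}\label{eq:colimit}
F_g\simeq\colim_{(I,(g_i))\in J_g}\ \prod_{i\in I}F_{g_i},
\end{equation}
where $J_g\to J$ is the left fibration classified by $I\mapsto G^I\times_G\{g\}$.

The $\infty$-category $J_g$ is weakly contractible. Indeed, consider the endofunctor sending $(g_i)_{i\in I}$ to the family indexed by $I\sqcup I$ that is $(g_i)$ on the first copy and $0$ on the second. The fold map $I\sqcup I\to I$ defines a natural transformation from it to the identity. The projection $I\sqcup I\to\{1,2\}$ defines one to the constant functor with value $(g,0)$.

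\emph{Step 4: induction.} Suppose that all $F_g$ are $(j-1)$-connected, where $j\geq1$. Then~\eqref{eq:colimit} is a colimit of $(j-1)$-connected spaces over a weakly contractible $\infty$-category. By the van Kampen theorem if $j=1$, and by the Hurewicz theorem if $j\geq2$, the group $\pi_jF_g$ is normally generated by the images of the maps~\eqref{eq:addition}. It is thus trivial by Step~2. Hence all $F_g$ are contractible.
\end{proof}

\section{Comparison with K-theory}\label{sec:K}

In \S\ref{ssec:moving} we prove a moving lemma for finite flat correspondences. In \S\ref{ssec:covers} we use it to compute the homotopy groups of $G$, and in \S\ref{ssec:conclusion} we deduce the results stated in the introduction.

Throughout this section, $d\geq1$ and $T=(\P^1)^d$.

\subsection{Moving finite flat correspondences}\label{ssec:moving}

\subsubsection{}
Let $V$ be affine and let $X\in\CM_d(V)$. For an affine $V$-scheme $W$, let $\Cor^X_0(W)$ be the groupoid of spans
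\[
\begin{tikzcd}
 & C\ar{dl}\ar{dr}{(z_1,\dotsc,z_d)} & \\
X_W & & T
\end{tikzcd}
\]
whose left leg is finite locally free. For $1\leq i\leq d$, let $\Cor_i^X(W)\subset\Cor_{i-1}^X(W)$ be the full subgroupoid of spans for which $(z_1,\dotsc,z_i)\colon C\to(\P^1)^i_W$ has fibers of dimension at most $d-i$. These are presheaves of commutative monoids under disjoint union, and they satisfy closed gluing. If $C\in\Cor_d^X(W)$, then $C$ is finite over $T_W$, hence finite locally free over $T_W$, as in the proof of Lemma~\ref{lem:archimedean}.

\begin{prop}\label{prop:moving}
The map $\Lhtp\Cor^X_d(V)^\gp\to\Lhtp\Cor^X_0(V)^\gp$ is an equivalence.
\end{prop}

\begin{proof}
Fix $1\leq i\leq d$, and let $N'=\Lhtp\Cor_i^X(V)$ and $N=\Lhtp\Cor_{i-1}^X(V)$. We show that $N'^{\gp}\to N^\gp$ is an equivalence. Let $C\in\Cor_{i-1}^X(W)$ be a test family, with $W=V_\Sigma$. We claim that for every large enough $\nu$ there is a chain of allowed homotopies
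\begin{equation}\label{eq:moving}
\nu C\sqcup C'\sim C''\quad\text{with}\quad C',C''\in\Cor_i^X(W).
\end{equation}

Let $f$ be the section of $\sH=z_i^*\sO(1)\boxtimes\sO(1)$ that cuts out the graph of $z_i$ in $C\times\P^1$. Apply Lemma~\ref{lem:good} to $C\to(\P^1)^{i-1}_W$ with $e=d-i+1$, obtaining $R$, $g$, and $h$. From now on we regard $f$ as a section over $C_R\times\P^1$. A scheme over $C_R\times\P^1$ that is finite locally free over $C_R$ defines an object of $\Cor^X_{i-1}(W)$: we replace $z_i$ by the projection to $\P^1$ and keep the other coordinates. With this convention, $Z(f)=C_R$, while $Z(g)$ and $Z(h)$ lie in $\Cor^X_i(W)$.

Let $E=Z(fg)$. Over a simplex of $\Sigma_0$, both $Z(f)$ and $Z(g)$ lie in $\Cor_i^X$, and hence so does $E$. It follows that
\[
Z((1-t)fg+th)
\]
is an allowed homotopy from $E$ to $Z(h)$. It also follows that every homotopy that is finite over $E\times\A^1$ is allowed.

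Let $\sN$ be the restriction of $\sH^{-1}$ to $Z(g)$, so that there is an exact sequence $0\to\sN\to\sO_E\to\sO_{Z(f)}\to0$. We apply \S\ref{ssec:homotopies} to $E\in\CM_0(C_R)$ and obtain allowed homotopies
\begin{gather*}
2E\sim E[\sO_E]\sim E[\sN\oplus\sO_{Z(f)}]\sim E[\sN]\sqcup Z(f),\\
E[\sN]\sqcup Z(g)\sim E[\sN\oplus\sO_{Z(g)}]\sim E\sqcup Z(g)[\sN].
\end{gather*}
Combining them and replacing $E$ by $Z(h)$ gives
\[
C_R\sqcup Z(h)\sqcup Z(g)[\sN]\sim 2Z(h)\sqcup Z(g).
\]
Finally, $\Spec R\sim\nu\Spec\Z$ in $\FFlat(\Z)$ by~\eqref{eq:rees}. Taking the product with $C$ gives allowed homotopies $C_R\sim\nu C$. This proves~\eqref{eq:moving}.

When $\Sigma$ is a point, \eqref{eq:moving} shows that every element of $\pi_0N$ is a summand of an element coming from $\pi_0N'$. By the group completion theorem \cite{McDuffSegal}, $H_*(N^\gp,N'^{\gp})$ is therefore the localization of $H_*(N,N')$ at $\pi_0N'$.

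In general, the homotopy classes of maps $(\lvert\Sigma\rvert,\lvert\Sigma_0\rvert)\to(N^\gp,N'^{\gp})$ form an abelian group, and those that factor through $(N'^{\gp},N'^{\gp})$ form a subgroup. By~\eqref{eq:moving}, this subgroup contains $\nu[C]$ and $(\nu+1)[C]$, hence $[C]$. By Lemma~\ref{lem:test}, the localization map $H_*(N,N')\to H_*(N^\gp,N'^{\gp})$ is zero, so its target is zero. A homology isomorphism of grouplike $\sE_\infty$-spaces is an equivalence.
\end{proof}

\subsection{Finite covers of $T$}\label{ssec:covers}

\subsubsection{}
Let $\CM_d^+$ be defined like $\CM_d$, but allowing empty fibers, and let $G(V)=\Lhtp\CM^+_d(V)^\gp$. For $V$ connected and affine, this is the space $G$ of \S\ref{ssec:gp}. The map $\chi$ takes disjoint unions to sums, so it extends to an $\sE_\infty$-map $\chi\colon G\to\Lhtp K$.

For a scheme $Y$, put $\Psi(Y)=\Lhtp\Vect(Y)^\gp$. If $Y$ is affine, then $\Psi(Y)=\Lhtp K(Y)$. For every $Y$, forgetting the algebra structure induces an equivalence
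\[
\Lhtp\FFlat(Y)^\gp\simeq\Psi(Y)
\]
by \cite[Theorem 3.1]{HJNTY}. Regarding a finite locally free $T_V$-scheme as a $V$-scheme, we therefore obtain a natural $\sE_\infty$-map
\[
\theta\colon\Psi(T_V)\simeq\Lhtp\FFlat(T_V)^\gp\to G(V).
\]
By construction, $\chi\circ\theta$ is the derived pushforward along $T_V\to V$. Moreover, $\theta\circ\phi_*\simeq\theta$ for every finite locally free map $\phi\colon T\to T$, since composing with $\phi$ does not change the underlying $V$-scheme.

\begin{prop}\label{prop:section}
If $V$ is connected and affine, the map of spaces $\theta\colon\Psi(T_V)\to G(V)$ has a section up to homotopy.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the category of pairs $(V,X)$ with $V$ affine and $X\in\CM_d(V)$, whose morphisms are Cartesian squares. The forgetful maps form a commutative square of presheaves on $\mathcal C$:
\[
\begin{tikzcd}
\Lhtp\Cor^X_d(V)^\gp\ar{r}\ar{d}[swap]{\simeq} & \Lhtp\FFlat(T_V)^\gp\ar{d}{\theta}\\
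\Lhtp\Cor^X_0(V)^\gp\ar{r} & G(V).
\end{tikzcd}
\]
The left vertical map is an equivalence by Proposition~\ref{prop:moving}. The lower left presheaf has a global section, given by $C=X$ with the constant map to $(\infty,\dotsc,\infty)\in T$. Its image in $G(V)$ is the class of $X$, which therefore lifts to a global section of the upper right presheaf.

For a presheaf $F$ on affine schemes, a global section of $(V,X)\mapsto F(V)$ is the same as a map $\CM_d\to F$. Thus the canonical map $\CM_d\to G$ factors through $\theta$. Since the source and target of $\theta$ are $\A^1$-invariant, the map $\Lhtp\CM_d\to G$ also factors through $\theta$. On a connected affine scheme, that map is an equivalence by Theorem~\ref{thm:grouplike}.
\end{proof}

\begin{lem}\label{lem:P1}
For every scheme $Y$ and every $j\geq0$, the group $\pi_j\Psi(Y\times\P^1)$ is generated by the classes $a\boxtimes\sO$ and $a\boxtimes\sO(-1)$ with $a\in\pi_j\Psi(Y)$.
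\end{lem}

\begin{proof}
Let $p$ be the projection along $\P^1$. The simplicial monoid $\Vect(\Delta^\bullet_Y\times\P^1)$ is the increasing union over $m$ of the submonoids of bundles $\sE$ with $R^1p_*\sE(m-1)=0$. Every class in $\pi_j\Psi(Y\times\P^1)$ therefore comes from the group completion of one of them. For such $\sE$, we have Quillen's canonical resolution \cite[\S8]{Quillen}
\[
0\to\sE_1\boxtimes\sO(-m-1)\to\sE_0\boxtimes\sO(-m)\to\sE\to0,
\]
where the vector bundles $\sE_0$ and $\sE_1$ are additive in $\sE$ and compatible with base change. By \ref{sssec:exact}, the class has the form $a\boxtimes\sO(-m)-b\boxtimes\sO(-m-1)$. The Euler sequences $0\to\sO(k-2)\to\sO(k-1)^{\oplus2}\to\sO(k)\to0$ then express it in terms of the stated generators.
\end{proof}

\begin{thm}\label{thm:stable}
If $V$ is connected and affine, then $\chi\colon G(V)\to\Lhtp K(V)$ is an equivalence.
\end{thm}

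\begin{proof}
Fix $j\geq 0$. By Proposition~\ref{prop:section} and Lemma~\ref{lem:P1}, the group $\pi_jG(V)$ is generated by the elements
\[
\theta(a\boxtimes\sO(k_1)\boxtimes\dotsb\boxtimes\sO(k_d)),\qquad a\in\pi_j\Psi(V),\quad k_i\in\{0,-1\}.
\]
Let $\phi\colon T\to T$ be the squaring map on the $i$th factor. Writing that factor last, we have $\phi_*(b\boxtimes\sO)=b\boxtimes\sO+b\boxtimes\sO(-1)$ for every class $b$ on the remaining factors. Since $\theta\phi_*\simeq\theta$, it follows that $\theta(b\boxtimes\sO(-1))=0$. So all generators with some $k_i=-1$ vanish, and the homomorphism
\[
\pi_j\Lhtp K(V)=\pi_j\Psi(V)\to\pi_jG(V),\qquad a\mapsto\theta(a\boxtimes\sO_T),
\]
is surjective. Its composite with $\chi$ is the identity, because $R\Gamma(T,\sO_T)=\Z$. Hence $\chi$ is bijective on $\pi_j$. Being a map of grouplike $\sE_\infty$-spaces, it is an equivalence.
\end{proof}

\subsection{Proofs of the main results}\label{ssec:conclusion}

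\begin{proof}[Proof of Theorem~\ref{thm:main}]
Both $K$ and $\CM_d$ commute with finite products and filtered colimits of rings. For $\CM_d$, this follows from the limit theorems of \cite[\S\S8, 11.2, 12.2]{EGA}, since our conditions on the fibers of a flat, proper, finitely presented morphism are open on the base. We may therefore assume that $A$ is of finite type over $\Z$ and that $V=\Spec A$ is connected. The map in question is then the composite
\[
\Lhtp\CM_d(V)\to G(V)\to\Lhtp K(V)
\]
of the equivalences of Theorems~\ref{thm:grouplike} and~\ref{thm:stable}. The last assertion follows from the homotopy invariance of K-theory for regular Noetherian rings \cite{Quillen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
On smooth $S$-schemes, $K$ is an $\A^1$-invariant Nisnevich sheaf. It is the motivic localization of $\Z\times\mathrm{BGL}_\infty$ \cite[\S4]{MV} and the infinite loop space of $\mathrm{KGL}$. By Theorem~\ref{thm:main}, the map $\Lhtp\CM_d\to K$ is an equivalence on affine schemes, hence a Zariski-local equivalence. It identifies $\Lhtp\CM_{d,n}$ with the part of $K$ of rank $n$, which proves (1). Assertion (2) follows from the standard computation of the oriented cohomology of $\mathrm{BGL}_\infty$.
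\end{proof}

\end{document}
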